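\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal Bounds for Non-Contractible Cycles\\ in Triangulations on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{edge-width} of a triangulation on a surface is the length of its shortest non-contractible cycle. Albertson and Hutchinson (1978) bounded the edge-width of an $n$-vertex triangulation on an orientable surface by $\sqrt{2n}$. Liu and Pelsmajer (2011) obtained $2\sqrt n$ for non-orientable surfaces and asked for the best constant.

We find the optimal bound in both cases.
(i) On every surface other than the sphere and the projective plane, edge-width $k$ forces at least $\lceil 3k^2/4\rceil$ vertices, and this number is attained for every $k\ge3$. Hence the largest edge-width of an orientable triangulation with $n\ge7$ vertices is exactly $\lfloor\sqrt{4n/3}\rfloor$.
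(ii) The best constant for non-orientable surfaces is $5/4$.

Along the way we show that the triangular grid has the least growth possible for a triangulation of the plane with a bi-infinite geodesic: for every $r$, such a triangulation has a ball of radius $r$ with at least $3r^2+3r+1$ vertices.
\end{abstract}

\noindent\textbf{Math. Subj. Class.}: 05C10, 05C12, 52C30

\section{Introduction}\label{S:intro}

All graphs in this paper are simple. They are finite, apart from the triangulations of the plane that serve as universal covers.

\medskip

A \emph{triangulation} on a surface is an embedded graph whose faces are all disks bounded by $3$-cycles. If the surface is not the sphere, its \emph{edge-width} is the minimum length of a non-contractible cycle. A standard way to extend a theorem from the plane to other surfaces is to cut along such cycles, so it is useful to know how long a shortest one can be.

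Albertson and Hutchinson~\cite{AH}, in their work on independent sets, proved that an $n$-vertex triangulation on an orientable surface has edge-width at most $\sqrt{2n}$. Hutchinson~\cite{Hut} later obtained $O(\sqrt{n/g}\,\log g)$ for orientable genus $g\ge2$, which is stronger when $g$ is large. Liu and Pelsmajer~\cite{LP} needed a bound on all surfaces for their study of dominating sets. They proved the bound $2\sqrt n$ in the non-orientable case and posed the following question.

\begin{question}[Liu and Pelsmajer~\cite{LP}]\label{Q:LP}
What is the least $c$ such that every $n$-vertex triangulation on a non-orientable surface has edge-width at most $c\sqrt n$?
\end{question}

We answer this question and also solve the orientable problem exactly. Our main theorem covers every surface with infinite fundamental group.

\begin{theorem}\label{T:main}
Let $G$ be an $n$-vertex triangulation of edge-width $k$ on a surface other than the sphere and the projective plane. Then
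\[ n\ge\left\lceil \frac{3k^2}{4}\right\rceil. \]
For every $k\ge3$, equality holds for a triangulation on the torus.
\end{theorem}

Inserting a vertex of degree $3$ into a face does not change the edge-width. So for every $n\ge7$, the maximum edge-width of an $n$-vertex triangulation on an orientable surface is exactly $\lfloor\sqrt{4n/3}\rfloor$.

The bound $\sqrt{2n}$ corresponds to finding about $4j$ vertices at distance $j$ from a vertex on a shortest non-contractible cycle. In the triangular grid that number is $6j$. A particular vertex may well have fewer, but we show that $6j$ is a lower bound on average along any bi-infinite geodesic. This gives the following result.

\begin{theorem}\label{T:growth}
If a triangulation of the plane contains a bi-infinite geodesic, then for every $r\ge1$ it has a ball of radius $r$ with at least $3r^2+3r+1$ vertices.
\end{theorem}

The triangular grid gives equality. Some hypothesis is needed, since balls in a capped half-infinite tube grow linearly.

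The projective plane is a real exception to Theorem~\ref{T:main}, and its extremal triangulations come from a classical problem in discrete geometry. A simple arrangement of $m\ge4$ pseudolines has at most $m(m-1)/3$ triangular cells, and it is called \emph{perfect} if it has that many.

\begin{theorem}\label{T:proj}
An $n$-vertex triangulation of edge-width $k$ on the projective plane satisfies
\[ n\ge\frac{2k^2-k+3}{3}. \]
Equality holds if and only if its medial graph is a perfect arrangement of $2k$ pseudolines. Every perfect arrangement of $2k\ge6$ pseudolines arises in this way. In particular, equality is attained whenever $k=2^t+1$ with $t\ge1$.
\end{theorem}

Combining Theorems~\ref{T:main} and~\ref{T:proj}, we settle Question~\ref{Q:LP}.

\begin{theorem}\label{T:54}
Every $n$-vertex triangulation on a surface other than the sphere has a non-contractible cycle of length at most $\frac54\sqrt n$. The constant is attained by a $16$-vertex triangulation on the projective plane.
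\end{theorem}

If finitely many triangulations are ignored, then by the same two theorems the best constant tends to $\sqrt{3/2}\approx1.225$.

\begin{remark}\label{R:ico}
In~\cite{LP} it is stated that $c\ge3/\sqrt5\approx1.34$, which would contradict Theorem~\ref{T:54}. The example given there is an icosahedron with each face divided into $q^2$ triangles and with opposite points identified. Its edge-width is smaller than the claimed $3q$. The ten faces that avoid two opposite vertices of the icosahedron form a band. For even $q$, the midline of this band is a cycle of length $5q$ that is invariant under the antipodal map. Its image is a non-contractible cycle of length $5q/2$.
\end{remark}

\begin{remark}\label{R:credit}
Several earlier results are close to ours. Schrijver~\cite{Sch} proved that a graph of face-width $k$ on the torus has $\lfloor3k/4\rfloor$ disjoint non-contractible cycles. This gives $n\ge k\lfloor3k/4\rfloor$, which is nearly the torus case of Theorem~\ref{T:main}. His proof uses the geometry of numbers and is specific to the torus.

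Theorems~\ref{T:main} and~\ref{T:growth} are discrete counterparts of a theorem of Gromov~\cite[Section~5.2]{Gro}. It states that a closed Riemannian surface with infinite fundamental group and systole $\ell$ has a ball of radius $\ell/2$ and area at least $3\ell^2/4$. We were guided by that theorem and by Go\l\k{a}b's use of an inscribed hexagon to bound the length of the unit circle in a normed plane~\cite{Gol}, and we claim no novelty for the hexagon idea itself. The Riemannian theorem does not yield ours through the usual comparison with triangulations~\cite{CHM}, which loses constant factors and counts triangles rather than vertices. For growth, the closest result we know is that of Benjamini and Georgakopoulos~\cite{BG}: planar triangulations of uniform subquadratic growth are quasi-isometric to trees.

The inequality in Theorem~\ref{T:proj} is a short consequence of a theorem of Lins~\cite{Lins}, and the edge count behind it is also known from Randby's description of minimal projective embeddings~\cite{Ran}. What we add there is the equality case. Upper bounds on the size of triangulations that are minimal for their edge-width were recently found by Delecroix, Fontaine, and de Mesmay~\cite{DFM}.
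\end{remark}

We do not determine the best constant for each individual surface.

\begin{question}
By how much can the coefficient $3/4$ in Theorem~\ref{T:main} be increased on the Klein bottle?
\end{question}

Section~\ref{S:def} fixes notation and collects the facts we use. In Section~\ref{S:main} we deduce Theorem~\ref{T:main} from an averaging lemma; even values of $k$ need an additional argument. Section~\ref{S:avg} proves that lemma and Theorem~\ref{T:growth}. Section~\ref{S:proj} contains the proofs of Theorems~\ref{T:proj} and~\ref{T:54}. In Section~\ref{S:cor} we extend the bounds to arbitrary embedded graphs and apply them to isometric fillings of a cycle by a disk.

\section{Definitions and Preliminaries}\label{S:def}

We write $|W|$ for the number of edges of a path, cycle, or walk $W$, and $d(u,v)$ for the distance between vertices $u$ and $v$. Let
\[ N_j(v)=\{u: d(u,v)=j\}\qquad\text{and}\qquad N_j[v]=\{u:d(u,v)\le j\}. \]
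A \emph{bi-infinite geodesic} is a sequence of vertices $(v_s)_{s\in\mathbb Z}$ with $d(v_s,v_t)=|s-t|$ for all $s$ and $t$.

A \emph{surface} is a compact connected $2$-manifold without boundary; see~\cite{MT} for background. Every non-contractible closed walk contains a non-contractible cycle, so the edge-width is also the minimum length of a non-contractible closed walk.

By a \emph{triangulation of the plane} we mean an infinite, locally finite simplicial complex homeomorphic to $\mathbb R^2$, which we identify with its graph. A cycle in such a triangulation bounds a disk made of finitely many triangles. Points of the open disk are \emph{inside} the cycle, and points not in the closed disk are \emph{outside} it.

\begin{lemma}\label{L:ring}
Let $v$ be a vertex in a triangulation of the plane, and let $j\ge1$. There is a cycle $C$ with $V(C)\subseteq N_j(v)$ such that $v$ is inside $C$.
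\end{lemma}

\begin{proof}
Let $K$ be the finite set of triangles that have a vertex in $N_{j-1}[v]$. Let $Z$ be the set of edges that lie in exactly one triangle of $K$. An edge with an endpoint in $N_{j-1}[v]$ lies in two triangles of $K$, so every edge of $Z$ has both endpoints in $N_j(v)$.

Since $Z$ is the boundary of $K$ modulo $2$, it is a union of edge-disjoint cycles. Take an arc in general position from $v$ to a point that is outside all these cycles and in no triangle of $K$. It crosses $Z$ an odd number of times, so it crosses one of the cycles an odd number of times. Then $v$ is inside that cycle.
\end{proof}

We call such a cycle a \emph{$j$-ring around $v$}.

\medskip

Now let $G$ be a triangulation of edge-width $k$ on a surface other than the sphere and the projective plane. The universal cover of the surface is a plane. Thus $G$ lifts to a triangulation $\Gamma$ of the plane, with covering map $p\colon\Gamma\to G$. Two vertices of $\Gamma$ are \emph{equivalent} if they have the same image under $p$. The deck transformations are automorphisms of $\Gamma$, and they act freely and transitively on each equivalence class. A path between distinct equivalent vertices projects to a non-contractible closed walk. Therefore
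\begin{equation}\label{eq:far}
d(u,u')\ge k\quad\text{whenever $u$ and $u'$ are distinct and equivalent.}
\end{equation}

\begin{lemma}\label{L:line}
The cover $\Gamma$ contains a bi-infinite geodesic.
\end{lemma}

\begin{proof}
As $\Gamma$ is infinite, connected, and locally finite, it contains a shortest path of length $2m$ for every $m$. There are only finitely many equivalence classes. So after applying deck transformations, we may assume that infinitely many of these paths have the same midpoint. K\H{o}nig's lemma now gives a bi-infinite path all of whose finite subpaths are shortest paths.
\end{proof}

\medskip

The remaining definitions are needed only for the projective plane. The \emph{medial graph} $M$ of a triangulation $G$ has a vertex at the midpoint of each edge of $G$, and in each face of $G$ the three midpoints are joined by a triangle. The graph $M$ is $4$-regular. It has one face for each vertex of $G$ and one triangular face for each face of $G$. Every edge of $M$ lies between a face of the first kind and a face of the second kind.

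A \emph{pseudoline} is a non-contractible simple closed curve in the projective plane. A closed curve in general position crosses a pseudoline an odd number of times if the curve is non-contractible, and an even number of times otherwise. In a \emph{simple arrangement}, any two pseudolines meet in exactly one point, where they cross, and no three have a common point. A simple arrangement of $m\ge4$ pseudolines is thus a $4$-regular embedded graph with $\binom m2$ vertices and $m(m-1)$ edges. By Euler's formula it has $\binom m2+1$ faces, called \emph{cells}.

No edge of such an arrangement borders two triangular cells. Indeed, suppose that an edge of pseudoline $a$ with endpoints on $b$ and $c$ did so. Both triangles would have $b\cap c$ as their third vertex. Then $b$ would consist of just two edges, forcing $m=3$. Hence there are at most $m(m-1)/3$ triangular cells, and in a perfect arrangement every edge borders exactly one of them.

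We use the following published results.

\begin{theorem}[Lins~\cite{Lins}]\label{T:Lins}
Let $H$ be an Eulerian graph embedded in the projective plane. The maximum number of pairwise edge-disjoint non-contractible cycles in $H$ equals the minimum number of crossings with $H$ of a non-contractible closed curve that avoids $V(H)$.
\end{theorem}

\begin{theorem}\label{T:arr}
\begin{itemize}
\item[(a)] {\rm (Forge and Ram\'irez Alfons\'in~\cite{FR})} For every $t\ge0$, there is a perfect arrangement of $2^{t+1}+2$ lines.
\item[(b)] {\rm (Roudneff; see~\cite[Section~1]{BBL})} There is no perfect arrangement of $12$ pseudolines.
\end{itemize}
\end{theorem}

Part (b) is used only for edge-width $6$ in the proof of Theorem~\ref{T:54}.

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

The key to the proof is the following lemma, which we prove in Section~\ref{S:avg}.

\begin{lemma}\label{L:avg}
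Let $\Gamma$ be a triangulation of the plane that contains a bi-infinite geodesic, and let $a_1,\dots,a_r$ be nonnegative integers. Then $\Gamma$ has a vertex $v$ such that
\[ \sum_{j=1}^r a_j\,|N_j(v)|\ \ge\ \sum_{j=1}^r 6j\,a_j. \]
\end{lemma}

Let $G$, $n$, and $k$ be as in Theorem~\ref{T:main}, and let $p\colon\Gamma\to G$ be the universal cover. By Lemma~\ref{L:line}, Lemma~\ref{L:avg} applies to $\Gamma$.

\subsection{When $k$ is odd}

Let $k=2r+1$. Taking every $a_j=1$ in Lemma~\ref{L:avg}, we get a vertex $v$ with $|N_r[v]|\ge 1+\sum_{j=1}^r6j=3r^2+3r+1$. Any two vertices of $N_r[v]$ are at distance at most $2r$, so by~\eqref{eq:far} the map $p$ is injective on $N_r[v]$. Therefore
\[ n\ge3r^2+3r+1=\left\lceil\frac{3k^2}4\right\rceil. \]

\subsection{When $k$ is even}

Let $k=2r$, where $r\ge2$. We must show that $n\ge3r^2$. We will use the following consequences of~\eqref{eq:far}, which hold for every vertex $v$ of $\Gamma$.
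\begin{itemize}
\item[(P1)] No vertex of $N_{r-1}[v]$ is equivalent to a different vertex of $N_r[v]$.
\item[(P2)] If $v'\ne v$ is equivalent to $v$, then $N_{r-1}[v]$ and $N_{r-1}[v']$ are disjoint and no edge joins them.
\end{itemize}

The difficulty is that $p$ need not be injective on $N_r(v)$. Call $v$ a \emph{branch vertex} if $N_r(v)$ contains three distinct equivalent vertices.

Suppose first that $\Gamma$ has no branch vertex. Apply Lemma~\ref{L:avg} with $a_1=\dots=a_{r-1}=2$ and $a_r=1$. We obtain $v$ with
\[ 2|N_{r-1}[v]|+|N_r(v)|\ \ge\ 2(3r^2-3r+1)+6r=6r^2+2. \]
Since $p$ is at most two-to-one on $N_r(v)$, property (P1) gives
\[ n\ge|N_{r-1}[v]|+\tfrac12|N_r(v)|\ge3r^2+1. \]

It remains to treat the case that $\Gamma$ has a branch vertex. Here we count the vertices in two balls instead of one. We need two lemmas.

\begin{lemma}\label{L:pocket}
Let $C$ be a cycle of $\Gamma$ with $V(C)\subseteq N_{r-1}[z]$. If $z'\ne z$ is equivalent to $z$, then $z'$ is outside $C$.
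\end{lemma}

\begin{proof}
Let $g$ be the deck transformation with $g(z)=z'$. The subgraph induced by $N_{r-1}[z']$ is connected and contains both $z'$ and $g(C)$. By (P2), it is disjoint from $C$. So if $z'$ is not outside $C$, then all of $g(C)$ is inside $C$. The disk bounded by $g(C)$ then has fewer triangles than the disk bounded by $C$. This is impossible, because $g$ maps one disk onto the other.
\end{proof}

\begin{lemma}\label{L:branch}
Let $y_1,y_2,y_3$ be distinct equivalent vertices in $N_r(x)$. Then:
\begin{itemize}
\item[(a)] each $N_r(y_i)$ contains three distinct vertices equivalent to $x$, so $y_i$ is a branch vertex;
\item[(b)] $|N_j(x)|\ge6j$ for $1\le j\le r-1$;
\item[(c)] for $1\le j\le r-1$, at least three vertices of $N_j(x)$ have distance at least $r$ from every vertex equivalent to $y_1$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply to $x$ the three deck transformations that send $y_1$, $y_2$, and $y_3$ to $y_i$. The images lie in $N_r(y_i)$, and they are distinct because the action is free.

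Now fix $1\le j\le r-1$, and let $C$ be a $j$-ring around $x$. We first show that each $y_i$ is outside $C$. By (a), some $x'\in N_r(y_i)$ is equivalent to $x$ and different from $x$. Every vertex of a shortest $y_i,x'$-path has distance at least $d(x,x')-r\ge r$ from $x$, so this path avoids $C$. By Lemma~\ref{L:pocket}, $x'$ is outside $C$. Hence $y_i$ is too.

Since $x$ is inside $C$, a shortest $x,y_i$-path meets $C$ at some vertex $u_i$. As $d(x,u_i)=j$, we have $d(u_i,y_i)=r-j$. For $h\ne i$, it follows that
\[ d(u_h,u_i)\ge d(y_h,y_i)-2(r-j)\ge2j. \]
So $u_1,u_2,u_3$ divide $C$ into three paths, each of length at least $2j$. This proves (b).

The path from $u_h$ to $u_i$ begins in $N_{r-1}[y_h]$ and ends in $N_{r-1}[y_i]$. By (P2), it has an internal vertex that belongs to none of the sets $N_{r-1}[y]$ with $y$ equivalent to $y_1$. The three paths supply three such vertices, which proves (c).
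\end{proof}

Let $x$ be a branch vertex, with $y_1,y_2,y_3$ as in Lemma~\ref{L:branch}. Define
\[ X=p(N_{r-1}[x])\qquad\text{and}\qquad Y=p(N_{r-1}[y_1]). \]
For a vertex $u$ of $\Gamma$, we have $p(u)\in Y$ if and only if $u$ is within distance $r-1$ of a vertex equivalent to $y_1$.

By Lemma~\ref{L:branch}(a), $y_1$ is a branch vertex, so part (b) applies to it. With (P1), this gives
\[ |Y|\ge1+\sum_{j=1}^{r-1}6j=3r^2-3r+1. \]
Since $x\in N_r(y_1)$, property (P1) also shows that $p(x)\notin Y$. Then Lemma~\ref{L:branch}(c) and (P1) give $|X\setminus Y|\ge1+3(r-1)$. Thus
\[ |X\cup Y|\ge3r^2-1, \]
and we need just one more vertex.

Let $C$ be an $r$-ring around $x$. By (P1), no vertex of $C$ projects into $X$. Suppose that every vertex of $C$ projects into $Y$. As $C$ is connected, (P2) implies that $V(C)\subseteq N_{r-1}[y]$ for a single vertex $y$ equivalent to $y_1$. Choose $i$ with $y_i\ne y$. By Lemma~\ref{L:pocket}, $y_i$ is outside $C$, so a shortest $x,y_i$-path must meet $C$. But its only vertex in $N_r(x)$ is $y_i$, which is not on $C$. This contradiction shows that some vertex of $G$ lies outside $X\cup Y$. Hence $n\ge3r^2$.

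\subsection{Triangulations that attain the bound}

Let $\omega=e^{i\pi/3}$. The triangular grid has vertex set $\mathbb Z[\omega]$, with two points adjacent when their Euclidean distance is $1$. Given $k\ge3$, let $a=\lceil k/2\rceil$, $b=\lfloor k/2\rfloor$, and $z=a+b\omega$. The sublattice $z\,\mathbb Z[\omega]$ has index
\[ |z|^2=a^2+ab+b^2=\left\lceil\frac{3k^2}4\right\rceil. \]
Its six shortest nonzero vectors are the $\omega^jz$, and each has graph distance $a+b=k$ from $0$. Every other nonzero vector in it has Euclidean length at least $\sqrt3\,|z|\ge3k/2$, and graph distance is at least Euclidean distance. So the quotient of the grid by this sublattice has edge-width $k$. It is simple because $k\ge3$, and it is a triangulation on the torus with $\lceil3k^2/4\rceil$ vertices.

Apart from Lemma~\ref{L:avg}, the proof of Theorem~\ref{T:main} is now complete. \qed

\section{Proof of Lemma~\ref{L:avg} and Theorem~\ref{T:growth}}\label{S:avg}

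Let $L=(v_s)_{s\in\mathbb Z}$ be a bi-infinite geodesic in a triangulation $\Gamma$ of the plane. Both results will follow from the next estimate.

\begin{lemma}\label{L:sum}
For all integers $j,T\ge1$,
\[ \sum_{s=1}^T|N_j(v_s)|\ \ge\ 6jT-2j^2. \]
\end{lemma}

\begin{proof}
Every bounded region of the plane meets only finitely many edges of $\Gamma$, so both ends of $L$ tend to infinity. Thus $L$ divides the plane into two unbounded sides, which we call \emph{upper} and \emph{lower}. Together with $L$ and the point at infinity, each side forms a closed disk.

For each $s\in\mathbb Z$, let $C_s$ be a $j$-ring around $v_s$. Each of the two halves of $L$ starting at $v_s$ must meet $C_s$. The only vertices of $L$ in $N_j(v_s)$ are $v_{s-j}$ and $v_{s+j}$, and they are not adjacent. So $C_s$ consists of two $v_{s-j},v_{s+j}$-paths that meet $L$ only at their endpoints.

These two paths run through different sides of $L$. Otherwise one side would be disjoint from $C_s$. Being connected and unbounded, that side would be outside $C_s$, yet it contains points arbitrarily close to $v_s$, which is inside $C_s$. Let $A_s$ be the upper path and $B_s$ the lower path.

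The endpoints of $A_s$ and $A_{s+j}$ alternate along $L$, in the order $v_{s-j},v_s,v_{s+j},v_{s+2j}$. Hence these paths have a common vertex $c_s$, and
\begin{equation}\label{eq:c}
d(c_s,v_s)=d(c_s,v_{s+j})=j.
\end{equation}

The path $A_s$ contains both $c_{s-j}$ and $c_s$. By~\eqref{eq:c}, each of these two vertices has distance exactly $j$ from one endpoint of $A_s$. The endpoints are at distance $2j$ from each other, so each of $c_{s-j}$ and $c_s$ has distance at least $j$ from both endpoints. Whichever of the two comes first on $A_s$, we obtain
\begin{equation}\label{eq:three}
|A_s|\ \ge\ j+d(c_{s-j},c_s)+j.
\end{equation}

The middle term of~\eqref{eq:three} may be zero for a particular $s$, but these terms can be chained together. For any integers $a$ and $q\ge0$, the triangle inequality and~\eqref{eq:c} give
\[ \sum_{i=1}^q d(c_{a+(i-1)j},c_{a+ij})\ \ge\ d(c_a,c_{a+qj})\ \ge\ d(v_a,v_{a+(q+1)j})-2j\ =\ (q-1)j. \]
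Apply this to each of the $j$ residue classes modulo $j$ in $\{1,\dots,T\}$, with $q$ equal to the size of the class. Summing yields
\[ \sum_{s=1}^T d(c_{s-j},c_s)\ \ge\ (T-j)j. \]
With~\eqref{eq:three}, this shows that $\sum_{s=1}^T|A_s|\ge3jT-j^2$. The same bound holds for the paths $B_s$. Finally, $|N_j(v_s)|\ge|C_s|=|A_s|+|B_s|$.
\end{proof}

To prove Lemma~\ref{L:avg}, choose $T>2\sum_{j=1}^r a_jj^2$. By Lemma~\ref{L:sum}, the average of $\sum_j a_j|N_j(v_s)|$ over $1\le s\le T$ is greater than $\sum_j6j\,a_j-1$. The numbers being averaged are integers, so one of them is at least $\sum_j6j\,a_j$. Theorem~\ref{T:growth} is the case $a_1=\dots=a_r=1$. \qed

\section{Short cycles in the projective plane}\label{S:proj}

We begin with the inequality in Theorem~\ref{T:proj}.

\begin{lemma}\label{L:medial}
Let $G$ be an $n$-vertex triangulation of edge-width $k$ on the projective plane. Then $3n-3\ge\binom{2k}2$, with equality if and only if the medial graph of $G$ is a perfect arrangement of $2k$ pseudolines.
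\end{lemma}

\begin{proof}
Let $M$ be the medial graph. By Euler's formula, $G$ has $3n-3$ edges and $2n-2$ faces, so $|V(M)|=3n-3$.

Consider a non-contractible closed curve that avoids $V(M)$ and crosses $M$ finitely often. It passes alternately through the two kinds of faces of $M$, so the number of crossings is even, say $2\ell$. It visits in turn the faces of $M$ belonging to $\ell$ vertices of $G$, and consecutive ones among these vertices lie on a common face of $G$. The curve is therefore homotopic to a closed walk in $G$ of length at most $\ell$. Hence $\ell\ge k$.

By Theorem~\ref{T:Lins}, $M$ has $2k$ edge-disjoint non-contractible cycles. Any two of them share a vertex, because any two non-contractible closed curves in the projective plane intersect. Since $M$ is $4$-regular, no vertex lies on three of them. Thus $|V(M)|\ge\binom{2k}2$.

Suppose that equality holds. Then any two of the cycles share exactly one vertex, and every vertex lies on two of them. In particular, the cycles use all the edges of $M$. Two pseudolines with only one common point must cross there, so $M$ is a simple arrangement of $2k$ pseudolines. The faces of $G$ give it $2n-2=2k(2k-1)/3$ triangular cells, so it is perfect.

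Conversely, if $M$ is a simple arrangement of $2k$ pseudolines, then $|V(M)|=\binom{2k}2$.
\end{proof}

\begin{lemma}\label{L:converse}
For $k\ge3$, every perfect arrangement of $2k$ pseudolines is the medial graph of a triangulation on the projective plane with edge-width $k$ and $(2k^2-k+3)/3$ vertices.
\end{lemma}

\begin{proof}
Every edge of the arrangement borders exactly one triangular cell. So the four cells around each crossing are alternately triangular and non-triangular. Place a vertex in each non-triangular cell. Through each crossing, draw an edge joining the vertices of the two non-triangular cells there. This gives an embedded graph $G$, possibly with loops or multiple edges, whose medial graph is the arrangement. Each face of $G$ is a disk with three sides, and
\[ |V(G)|=\binom{2k}2+1-\frac{2k(2k-1)}3=\frac{2k^2-k+3}3. \]

Each edge of $G$ crosses exactly two pseudolines, once each, and different edges cross different pairs. A closed walk crosses either all the pseudolines an odd number of times or all of them an even number of times. Since $2k>4$, a loop or a pair of parallel edges would do neither. Hence $G$ is simple.

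A non-contractible cycle crosses all $2k$ pseudolines, so it has at least $k$ edges. The edge-width cannot exceed $k$, by Lemma~\ref{L:medial} and the value of $|V(G)|$.
\end{proof}

Lemmas~\ref{L:medial} and~\ref{L:converse}, together with Theorem~\ref{T:arr}(a), prove Theorem~\ref{T:proj}. \qed

\begin{proof}[Proof of Theorem~\ref{T:54}]
Let $k$ be the edge-width. We must show that $n\ge16k^2/25$. If the surface is not the projective plane, this follows from Theorem~\ref{T:main}, since $3/4>16/25$.

On the projective plane, Theorem~\ref{T:proj} gives
\[ n-\frac{16k^2}{25}\ \ge\ \frac{2k^2-k+3}3-\frac{16k^2}{25}\ =\ \frac{(k-5)(2k-15)}{75}. \]
The right side is nonnegative unless $k\in\{6,7\}$. If $k=7$, then $n\ge\lceil94/3\rceil=32>16\cdot49/25$. If $k=6$, then $n\ge23$, and equality would require a perfect arrangement of $12$ pseudolines. By Theorem~\ref{T:arr}(b) there is none, so $n\ge24>16\cdot36/25$.

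For $k=5$, Theorem~\ref{T:proj} provides a triangulation with $16$ vertices, and $5=\frac54\sqrt{16}$.
\end{proof}

\begin{remark}
A $16$-vertex example is easy to describe. In each face of the dodecahedron, add a vertex adjacent to all five corners. This does not shorten distances between the old vertices, because two corners of a pentagon are already within distance $2$. Opposite vertices of the dodecahedron are at distance $5$, and opposite faces are at distance $3$. So each of the $32$ vertices is at distance $5$ from its antipode. Identifying antipodal points gives $16$ vertices and edge-width $5$.
\end{remark}

\section{Two consequences}\label{S:cor}

The \emph{face-width} of an embedded graph is the minimum number of points in which a non-contractible closed curve meets the graph.

\begin{corollary}
A graph embedded with face-width $k\ge3$ on a surface other than the sphere has at least $(2k^2-k+3)/3$ vertices if the surface is the projective plane, and at least $\lceil3k^2/4\rceil$ vertices otherwise.
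\end{corollary}

\begin{proof}
A graph of face-width at least $2$ has a block with the same face-width in which every face is a disk bounded by a cycle~\cite[Section~5.5]{MT}. Replace the graph by that block.

Suppose that $a,b,c,d$ are consecutive vertices on a face of length at least $4$, and that $ac$ and $bd$ are both edges. Closing each of these edges by an arc through the face gives two simple closed curves that cross exactly once. So both are non-contractible. Pushing one of them off its edge gives a non-contractible curve that meets the graph in only two points, a contradiction.

Thus we can add $ac$ or $bd$ inside the face. The graph remains simple and the face-width does not decrease. Repeating this step produces a triangulation on the same vertex set, whose edge-width is at least $k$. Now apply Theorem~\ref{T:main} or Theorem~\ref{T:proj}.
\end{proof}

A triangulated surface bounded by a cycle $C$ is an \emph{isometric filling} of $C$ if it contains no shortcut between two vertices of $C$. Briggs and Wells~\cite{BW} showed that an isometric filling of the $m$-cycle has at least $(\frac18-o(1))m^2$ vertices. He~\cite{He} constructed isometric fillings by disks with at most $(\frac16+o(1))m^2$ vertices. For even $m$, Theorem~\ref{T:proj} shows that this construction is asymptotically optimal among disks.

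\begin{corollary}
Let $m\ge6$ be even. Every triangulated disk that isometrically fills the $m$-cycle has at least $(m^2+2m+6)/6$ vertices. Equality is attained whenever $m=2^{t+1}+2$ with $t\ge1$.
\end{corollary}

\begin{proof}
Let $m=2k$, and let $D$ be such a disk. Identify opposite points of its boundary. The boundary has no chords, and opposite boundary vertices have no common neighbor. So the result is a triangulation $G$ on the projective plane with $|V(D)|-k$ vertices, in which the boundary has become a non-contractible $k$-cycle $C$.

A non-contractible closed walk in $G$ must meet $C$, so it splits into walks in $D$ between boundary vertices. Each of these can be replaced by a boundary walk with the same endpoints and no greater length. As $D$ is a disk, the replacement preserves the homotopy class. A non-contractible closed walk within $C$ has length at least $k$, so $G$ has edge-width $k$. By Theorem~\ref{T:proj},
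\[ |V(D)|\ge k+\frac{2k^2-k+3}3=\frac{m^2+2m+6}6. \]

For equality, take an extremal triangulation from Theorem~\ref{T:proj} and cut it along a non-contractible $k$-cycle. This gives a disk with the required number of vertices. A shortcut in this disk could be extended along the boundary to a walk of length less than $k$ between opposite vertices. That walk would project to a non-contractible closed walk of length less than $k$, which is impossible.
\end{proof}

The same identification, applied to the disks of~\cite{He}, shows that the minimum number of vertices in a triangulation of edge-width $k$ on the projective plane is $(\frac23+o(1))k^2$ as $k\to\infty$ through all integers.

\end{document}
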